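\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nin}{\mathrm{N}_{\mathrm{in}}^{\beta}(\phi)}
\newcommand{\Kb}{\mathrm{K}^{\beta}(\phi)}

\begin{document}
\title{Nodal domains of Maass forms from QUE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghosh, Reznikov and Sarnak showed, under the Lindel\"of Hypothesis, that a long
enough segment of the line of symmetry of the modular surface meets
$\gg t^{1/12-\ve}$ nodal domains of an even Hecke--Maass form with spectral
parameter $t$. We give a short proof whose only arithmetic input is Quantum
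Unique Ergodicity. It is unconditional, applies to every segment, and gives the
lower bound $t^{1/2}$.
\end{abstract}
\maketitle

\section{Introduction.}

The computations of Hejhal and Rackner \cite{HR92} show a Maass form of high
frequency cutting the modular surface into a great many regions of constant sign.
This note is about a simple way of producing such regions. Let
$\Gamma=\mathrm{PSL}_2(\mathbb{Z})$ and $\X=\Gamma\backslash\HH$, and let $\sigma$
be the isometry of $\X$ induced by $z\mapsto-\bar z$. Throughout, $\phi$ is a real
cusp form on $\X$ such that
\begin{itemize}
\item[(i)] $\Delta\phi+T^2\phi=0$, where $T=(\frac14+t_\phi^2)^{1/2}$,
\item[(ii)] $\phi\circ\sigma=\phi$,
\item[(iii)] $\phi$ is an eigenfunction of the Hecke operators,
\item[(iv)] $\|\phi\|_{L^2(\X)}=1$.
\end{itemize}
Limits are taken as $t_\phi\to\infty$.

The nodal domains of $\phi$ are the components of $\{\phi\neq0\}$. Bogomolny and
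Schmit \cite{BS02} predict that their number has order $t_\phi^2$. The fixed set
$\delta$ of $\sigma$ is the boundary of the triangle
\[
\mathcal F^+=\{z\in\HH:\ 0\le\Re z\le\tfrac12,\ |z|\ge1\},
\]
with vertical sides $\delta_1,\delta_2$ and circular side $\delta_3$. A nodal domain
that meets $\delta$ is preserved by $\sigma$, and is called \emph{inert}. For a
compact segment $\beta$ of positive length in one of the $\delta_j$, let $\Nin$ count
the nodal domains meeting $\beta$, and let $\Kb$ count the sign changes of $\phi$
along $\beta$. Ghosh, Reznikov and Sarnak \cite{GRS13} observed that
\begin{equation}\label{top}
\Nin\ge1+\tfrac12\Kb .
\end{equation}
Their main theorem \cite[Theorem 1.8]{GRS13} is that the Lindel\"of Hypothesis for
$L(s,\phi)$ implies $\Nin\gg_\ve t_\phi^{1/12-\ve}$, provided $\beta$ is a
sufficiently long segment of $\delta_1$ or $\delta_2$.

That proof has three analytic parts: a lower bound for $\int_\beta\phi^2$, drawn from
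the Quantum Unique Ergodicity (QUE) theorem of Lindenstrauss \cite{Lin06} and
Soundararajan \cite{So10}; an upper bound for integrals of $\phi$ over subsegments,
drawn from the Lindel\"of Hypothesis and \cite{HL94}; and the subconvex sup-norm
bound of Iwaniec and Sarnak \cite{IS95}. Jang and Jung \cite{JJ18} shortened the
first part by means of a Rellich identity, following \cite{CTZ13}. They also deduced
from QUE, by a positive-definiteness argument, that the number of sign changes tends
to infinity, with no rate. Jung and Young \cite{JY19} recast that argument in terms
of correlations at distance $\asymp1/T$. Recently Zenz \cite{Zen26} evaluated such
correlations and proved $\Kb\gg t_\phi^{1/6-\ve}$ unconditionally for
$\beta\subset\delta_1$. He uses QUE, Mellin transforms, shifted convolution sums,
mean values of Dirichlet polynomials, and \cite{IS95}. The exponent $1-\ve$ is known
under unproved moment hypotheses \cite{Ki26,KKL24,Zen26}.

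We now describe our argument. Shrinking $\beta$ cannot increase either count, so we
may suppose that
\begin{equation}\label{short}
\beta\text{ has length }\ell\le1\text{ and contains neither }i\text{ nor }e^{\pi i/3}.
\end{equation}
Let $f(s)$ be the restriction of $\phi$ to the geodesic through $\beta$, where $s$ is
arclength and $\beta=[0,\ell]$. We work with
\[
\psi(s)=f(s)+f\Big(s+\frac{3\pi}{T}\Big)
\]
in place of $f$. Away from the sign changes of $f$, the two functions have the same
sign. But passing to $\psi$ removes the waves $e^{\pm iTs}$ that run along $\beta$,
whose size QUE does not control. This makes both of the following statements easy to
prove.

\begin{thm}\label{thmA}
There is an absolute constant $r>0$ such that, for $\beta$ as in \eqref{short} and any
nonzero $k\in C_c^\infty(0,\ell)$ with $k\ge0$, the integral
\[
\int k(s)\,\psi(s)\,\psi\Big(s+\frac rT\Big)\dd s
\]
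tends to a negative limit.
\end{thm}

\begin{thm}\label{thmB}
Let $\beta$ be as in \eqref{short} and let $\ve>0$. There is a constant
$C=C(\beta,\ve)$ such that, for $T\ge C$ and every measurable $E\subset[0,\ell]$,
\[
\int_E\psi(s)^2\dd s\le\ve+C\,T^{1/2}|E| .
\]
\end{thm}

The integrand in Theorem \ref{thmA} is negative only on a set of measure
$O(\Kb/T)$, and Theorem \ref{thmB} forces that measure to be $\gg T^{-1/2}$. With
\eqref{top}, this gives the main result.

\begin{thm}\label{main}
Let $\beta$ be any fixed compact segment of positive length in $\delta_1$, $\delta_2$
or $\delta_3$. Then
\[
\Nin\ \ge\ 1+\tfrac12\Kb\ \gg_\beta\ t_\phi^{1/2}.
\]
\end{thm}

The results that we quote are QUE and Selberg's pre-trace formula. No Fourier
coefficients, $L$-functions or sup-norm bounds are used.

\begin{rem}
A reader willing to quote \cite{IS95}, as \cite{GRS13} and \cite{Zen26} do, can skip
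Section \ref{small}. The bound $\phi\ll T^{5/12+\ve}$ on compact sets gives
$\int_E\psi^2\ll T^{5/6+2\ve}|E|$. Used in place of Theorem \ref{thmB}, this yields
the exponent $\frac16-2\ve$, which already contains the theorem of \cite{GRS13}.
\end{rem}

\begin{rem}
Several of the ideas below are borrowed. The use of Green's formula together with QUE
is from \cite{CTZ13,JJ18}, and the appeal to positive-definiteness is from
\cite{JJ18}. Bounding the set of negative correlation by the number of sign changes
is from \cite{Zen26}. That paper also chooses its shift so as to cancel the
frequencies $\pm T$, and notes that the corresponding Bessel kernel then decays
faster. The proof of Theorem \ref{thmB} is a duality argument of
Hal\'asz--Montgomery type, with the kernel split as in B\'erard \cite{Be77}. Similar
arguments, going back to Bourgain, are used for $L^p$ bounds in \cite{Sog17,XZ17}.
What we add is the function $\psi$, for which the two theorems hold at once, and the
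use of Theorem \ref{thmB} as a substitute for the sup-norm.
\end{rem}

The Hecke operators enter only through QUE. So the bound $\Kb\gg t_\phi^{1/2}$ holds,
with the same proof, for any sequence of even eigenfunctions satisfying QUE on a
compact hyperbolic surface with a reflection. For almost all eigenfunctions on such a
surface, this may be compared with the logarithmic bound of \cite{Ze16}.

\section{Nodal domains and sign changes.}

We give a direct proof of \eqref{top}. The normal derivative of $\phi$ vanishes on
$\beta$. If $\phi$ vanished there too, then by (i) so would all its derivatives, which
is impossible for a nonzero analytic function. Hence $\phi$ has finitely many zeros
on $\beta$, and there are $n=\Kb+1$ points in order along $\beta$ at which its signs
alternate. Label each point by its nodal domain. This gives a word of length $n$ in
$m\le\Nin$ distinct letters, in which adjacent letters differ.

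The word has no subsequence $abab$ with $a\ne b$. For otherwise, join the two points
labelled $a$ by a path in the domain $a$, and do the same for $b$. The folding map
$\X\to\X/\sigma=\mathcal F^+$ fixes $\delta$ and preserves the values of $\phi$, so we
may take both paths in $\mathcal F^+$. With its cusp added, $\mathcal F^+$ is a closed
disc, and the endpoints of the two paths interlace on its boundary. The paths
therefore meet, so that $a=b$.

Every such word satisfies $n\le2m-1$ (see \cite{DS65}), which gives \eqref{top}. We
recall the induction, the case $n=1$ being clear. If the first letter $a$ does not
recur, delete it. If it does, write the word as $aW_1W_2$, where $W_2$ begins at the
second $a$. Then $W_1$ is nonempty and has no letter in common with $W_2$. If $W_j$
has $m_j$ distinct letters, we get $n\le1+(2m_1-1)+(2m_2-1)=2m-1$.

\section{Preliminaries and QUE.}

From now on $\beta$ satisfies \eqref{short}. We use the coordinates
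$(s,x)\in\R\times(-\frac\pi2,\frac\pi2)$ on $\HH$ given by $(s,x)\mapsto ie^{s+ix}$,
followed by an isometry that places $[0,\ell]\times\{0\}$ on $\beta$. The metric is
$q(x)(\mathrm ds^2+\mathrm dx^2)$ with $q(x)=\sec^2x$, and $f(s)=\phi(s,0)$. Since
$\phi$ is invariant under reflection in each side of $\mathcal F^+$,
\begin{equation}\label{pde}
L\phi=0,\qquad \phi_x(s,0)=0,\qquad\text{where }L=\partial_s^2+\partial_x^2+T^2q(x).
\end{equation}
A superscript $a$, $b$, $r$ or $r+b$ on a function denotes translation in $s$ on the
scale $1/T$. Thus $\phi^b(s,x)=\phi(s+b/T,x)$, and $\phi^b$ also satisfies
\eqref{pde}.

As $\beta$ contains no elliptic point, we can fix $0<\eta_0<1$ so that the closure of
\[
U=(-\eta_0,\ell+\eta_0)\times(-\eta_0,\eta_0)
\]
is disjoint from its translates by all $\gamma\in\Gamma\setminus\{1\}$. Integrals and
norms on $U$ are taken with respect to $\mathrm ds\,\mathrm dx$. The unit covectors at
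$(s,x)$ are
\[
\xi=(\xi_1,\xi_2)=\sec x\,(\cos\theta,\sin\theta),
\]
and $|\xi_1|,|\xi_2|\le2$ on $U$. We write $\langle\,\cdot\,\rangle$ for the mean over
$\theta\in[0,2\pi]$.

The QUE theorem \cite{Lin06,So10} says that the microlocal lifts of the measures
$\phi^2\,\mathrm{dArea}$ (see \cite{Ze87}) converge to the Liouville probability
measure on the unit cotangent bundle of $\X$. We need only test it against
differential operators. Since $\X$ has area $\pi/3$, the statement is this: if
$P=\sum_{|\alpha|\le m}p_\alpha\partial^\alpha$ with fixed
$p_\alpha\in C_c^\infty(U)$, then
\begin{equation}\label{que}
T^{-m}\iint\phi\cdot P\phi\ \longrightarrow\
\frac3\pi\iint\sum_{|\alpha|=m}p_\alpha\,\big\langle(i\xi)^\alpha\big\rangle .
\end{equation}

\begin{lem}\label{lemQ}
\textup{(1)} For a fixed multi-index $\alpha$ and a fixed compact set $V\subset U$,
uniformly for bounded $b$,
\[
\|\partial^\alpha\phi^b\|_{L^2(V)}\le(2T)^{|\alpha|}\big(|V|^{1/2}+o(1)\big).
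\]
\textup{(2)} For fixed $a,b\in\R$ and $\chi\in C_c^\infty(U)$,
\[
T^{-2}\iint\chi\,\phi^a\,\phi^b_{xx}\ \longrightarrow\
-\frac3\pi\iint\chi\,\big\langle\xi_2^2\,e^{i(b-a)\xi_1}\big\rangle .
\]
\end{lem}

\begin{proof}
(1) Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $V$. For large
$T$, the square of the norm is at most
\[
\iint\chi\,(\partial^\alpha\phi)^2
=(-1)^{|\alpha|}\iint\phi\,\partial^\alpha(\chi\,\partial^\alpha\phi).
\]
By \eqref{que} this is at most $(2T)^{2|\alpha|}(\iint\chi+o(1))$, and $\iint\chi$ can
be taken arbitrarily close to $|V|$.

(2) Translating $s$ by $a/T$ changes $\chi$ by $O(1/T)$, so by (1) we may take $a=0$.
By Taylor's formula with integral remainder, and (1),
\[
T^{-2}\Big\|\phi^b_{xx}-\sum_{j<N}\frac{b^j}{j!\,T^{j}}\,\partial_s^j\phi_{xx}
\Big\|_{L^2(\operatorname{supp}\chi)}
\le\frac{4\,(2|b|)^N}{N!}\big(|U|^{1/2}+o(1)\big).
\]
Apply \eqref{que} to each term of the sum, and then let $N\to\infty$.
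\end{proof}

\section{Restriction to segments of $\delta$.}

\subsection{Correlations.}

We prove Theorem \ref{thmA}. Put $g=f+T^{-2}f''$ and $c_k=\frac6\pi\int k$. By
\eqref{pde}, $\phi_{xx}(s,0)=-T^2g(s)$.

\begin{prop}\label{green}
The integral $\int kf^ag^b\dd s$ is uniformly bounded for bounded $a,b$. For fixed
$a,b$ it tends to $c_k\big\langle\sin^2\theta\;e^{i(b-a)\cos\theta}\big\rangle$.
\end{prop}

\begin{proof}
Let $\rho$ be smooth and nonincreasing on $[0,\infty)$, equal to $1$ near $0$ and to
$0$ on $[1,\infty)$. For $0<\eta<\eta_0$ put $\chi=k(s)\rho(x/\eta)$. Let $u=\phi^a$
and $v=\phi^b$. Since $Lu=0$ and $u_x(s,0)=0$, Green's formula on $x>0$ gives
\[
\iint_{x>0}u\,L(\chi v_x)=-\int k(s)\,u(s,0)\,v_{xx}(s,0)\dd s=T^2\int kf^ag^b\dd s .
\]
Differentiating $Lv=0$ gives $Lv_x=-T^2q'v$. Hence
\[
\int kf^ag^b\dd s=T^{-2}\iint_{x>0}u\,\Big(2\chi_xv_{xx}+2\chi_sv_{sx}-T^2q'\chi v
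+(\chi_{ss}+\chi_{xx})v_x\Big).
\]
Fixing $\eta$ and using Lemma \ref{lemQ}(1), we obtain the boundedness.

The functions $\chi_s$ and $q'\chi$ are bounded independently of $\eta$ and are
supported in a rectangle of area $O(\eta)$. By Cauchy--Schwarz and Lemma
\ref{lemQ}(1), the second and third terms therefore contribute $O(\eta)+o(1)$, and the
fourth contributes $O_\eta(1/T)$. In the first term $\chi_x$ vanishes near $x=0$, so
Lemma \ref{lemQ}(2) applies. That term tends to
\[
\frac6\pi\iint_{x>0}(-\chi_x)\,\big\langle\xi_2^2\,e^{i(b-a)\xi_1}\big\rangle
=c_k\big\langle\sin^2\theta\;e^{i(b-a)\cos\theta}\big\rangle+O(\eta),
\]
because $-\chi_x\ge0$ and $\int_0^\eta(-\chi_x)\dd x=k(s)$. Now let $\eta\to0$.
\end{proof}

To pass from $g$ to $\psi$ we use the identity behind Sturm's comparison theorem,
\begin{equation}\label{sturm}
F(0)+F(3\pi)=\int_0^{3\pi}\big(F(b)+F''(b)\big)\sin b\dd b,
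\end{equation}
which follows on integrating by parts twice. With $F(b)=f^{r+b}(s)$, and then with
$F(b)=e^{ib\cos\theta}$, it reads
\[
\psi^r=\int_0^{3\pi}g^{r+b}\sin b\dd b,\qquad
1+e^{3\pi i\cos\theta}=\int_0^{3\pi}\sin^2\theta\;e^{ib\cos\theta}\sin b\dd b .
\]
Also $\psi$ is the sum of $f^a$ over $a\in\{0,3\pi\}$. So for any fixed $r$,
Proposition \ref{green} and dominated convergence give
\[
\int k\,\psi\,\psi^r\dd s\ \longrightarrow\
c_k\big\langle|1+e^{3\pi i\cos\theta}|^2e^{ir\cos\theta}\big\rangle
=\frac{c_k}{\pi}\int_{-1}^1w(y)\,e^{iry}\dd y,
\]
where
\[
w(y)=\frac{2+2\cos3\pi y}{\sqrt{1-y^2}} .
\]
Extended by zero, $w$ is even and continuous on $\R$. If its Fourier transform were
nonnegative, then by Fourier inversion $w$ would be largest at $0$. But
\[
w(\tfrac23)=\frac{12}{\sqrt5}>4=w(0).
\]
So the limit is negative for some $r>0$ depending only on $w$. This proves Theorem
\ref{thmA}.

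\subsection{Small sets.}\label{small}

We prove Theorem \ref{thmB}. Fix a real even function $h_0$ with $h_0(0)=1$ whose
Fourier transform is smooth and compactly supported. For fixed $R\ge1$ put
\[
h(t)=\big(h_0(R(t-T))+h_0(R(t+T))\big)^2 .
\]
Then $h$ is even, entire, and nonnegative on $\R\cup i\R$, and $h(t_\phi)\to1$. It is
the Selberg transform of the point-pair invariant
\[
\kappa(d)=\frac1{2\pi}\int_0^\infty\omega_t(d)\,h(t)\,t\tanh(\pi t)\dd t,\qquad
\omega_t(d)=\big\langle(\cosh d+\sinh d\cos\theta)^{-\frac12+it}\big\rangle ,
\]
which we regard as an even function of the distance $d$. Like the Fourier transform
of $h$, it is supported in $|d|\ll R$; see \cite[\S1.8]{Iw02}. The pre-trace formula
\cite[Theorem 7.4]{Iw02} states that, locally uniformly,
\[
\sum_{\gamma\in\Gamma}\kappa\big(d(z,\gamma z')\big)
=\sum_jh(t_j)u_j(z)\overline{u_j(z')}
+\frac1{4\pi}\int_\R h(t)\,\mathcal E_t(z)\overline{\mathcal E_t(z')}\dd t .
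\]
Here the $u_j$ are an orthonormal basis for the discrete spectrum, which we take to
include $\phi$, and $\mathcal E_t$ is the Eisenstein series at $\frac12+it$. By
positivity, every real finite measure $\mu$ of compact support satisfies
\begin{equation}\label{pre}
h(t_\phi)\Big(\int\phi\dd\mu\Big)^2\le
\sum_{\gamma\in\Gamma}\iint\kappa\big(d(z,\gamma z')\big)\dd\mu(z)\dd\mu(z').
\end{equation}

\begin{lem}\label{kernel}
Let $\tau=3\pi/T$ and $d_0>0$. For large $T$,
\begin{align}
\kappa(d)&\ll_{R,d_0}T^{1/2}&&(d\ge d_0),\label{far}\\
\kappa(d)+\kappa(d+\tau)&\ll\frac TR\,(1+T|d|)^{-3/2}+T^{1/2}&&(|d|\le1).\label{near}
\end{align}
The implied constant in \eqref{near} does not depend on $R$.
\end{lem}

\begin{proof}
We use the classical estimates $|\omega_t|\le1$ and
\begin{equation}\label{sph}
\omega_t(d)=\Big(\frac{2}{\pi t\sinh d}\Big)^{1/2}\cos\Big(td-\frac\pi4\Big)
+O_D\big((td)^{-3/2}\big)\qquad(1/t\le d\le D).
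\end{equation}
The latter is stationary phase with large parameter $td$. Indeed, the phase
$d^{-1}\log(\cosh d+\sinh d\cos\theta)$ is smooth for $0\le d\le D$, and its only
critical points, $\theta=0$ and $\theta=\pi$, are nondegenerate.

The weight $h(t)\,t\tanh(\pi t)$ has mass $O(T/R)$ on $(0,\infty)$, and mass $O(1)$
outside the range $|t-T|\le T^{1/2}$. So we need only consider $t$ in this range. Then
\eqref{far} follows from \eqref{sph} with $D\asymp R$. For \eqref{near} it suffices to
show that
\[
\omega_t(d)+\omega_t(d+\tau)\ll(1+T|d|)^{-3/2}+T^{-1/2}.
\]
This is trivial for $|d|\le2\tau$, so by the symmetry $d\mapsto-d-\tau$ we may assume
$\tau\le d\le1$. Apply \eqref{sph} with $D=2$. From $d$ to $d+\tau$, the amplitude
changes by a factor $1+O(1/(Td))$, while the argument of the cosine increases by
$t\tau=3\pi+O(T^{-1/2})$. The two main terms therefore cancel to the required
accuracy.
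\end{proof}

Let $M=\int_E\psi^2$, and define a measure $\mu$ on $U$ by
\[
\int G\dd\mu=\int_E\psi(s)\big(G(s,0)+G(s+\tau,0)\big)\dd s ,
\]
so that $\int\phi\dd\mu=M$. The term $\gamma=1$ in \eqref{pre} is
\[
\int_E\int_E\psi(s)\psi(s')\sum_{d=\pm(s-s')}\big(\kappa(d)+\kappa(d+\tau)\big)
\dd s\dd s' .
\]
Only $O_{R,\beta}(1)$ other $\gamma$ contribute, and by the choice of $U$ they have
$d(z,\gamma z')\ge d_0$ for some $d_0=d_0(\beta)>0$. For large $T$, Lemma
\ref{kernel} therefore gives
\[
M^2\ll\frac TR\int_E\int_E\frac{|\psi(s)\psi(s')|}{(1+T|s-s'|)^{3/2}}\dd s\dd s'
+C_{R,\beta}\,T^{1/2}\Big(\int_E|\psi|\Big)^2,
\]
with an absolute implied constant. Since $2|\psi(s)\psi(s')|\le\psi(s)^2+\psi(s')^2$,
the first term is $O(M/R)$. Also $(\int_E|\psi|)^2\le|E|M$. Hence
\[
M\ll R^{-1}+C_{R,\beta}\,T^{1/2}|E|,
\]
and Theorem \ref{thmB} follows on taking $R$ large in terms of $\ve$.

\subsection{Proof of Theorem \ref{main}.}

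The first inequality is \eqref{top}. For the second we may assume \eqref{short}, and
also that $T$ is large, since $1+\frac12\Kb\ge1$. Fix a nonzero
$k\in C_c^\infty(0,\ell)$ with $0\le k\le1$. By Theorem \ref{thmA} there is a $c>0$
such that $\int k\,\psi\,\psi^r\le-c$ for all large $T$. Put
\[
E_0=\{s\in\operatorname{supp}k:\ \psi(s)\psi^r(s)<0\},\qquad E=E_0\cup(E_0+r/T).
\]
If $s\in E_0$, then $f$ takes both signs on $[s,\,s+(r+3\pi)/T]\subset(0,\ell)$, so
this interval contains a sign change. Thus $|E|\le2(r+3\pi)\Kb/T$. By Cauchy--Schwarz
and Theorem \ref{thmB} with $\ve=c/2$,
\[
c\ \le\ \int_{E_0}|\psi\,\psi^r|\ \le\ \int_E\psi^2\ \le\
\frac c2+2C(r+3\pi)\,\frac{\Kb}{T^{1/2}} .
\]
Hence $\Kb\gg_\beta T^{1/2}\ge t_\phi^{1/2}$. \qed

\end{document}
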